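# Pfister's bound over hereditarily pythagorean fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a real field such that every sum of squares in $K(x)$ is a sum of two squares. We prove that, for every $n$, every sum of squares in $K(x_1,\dots,x_n)$ is a sum of $2^n$ squares. In particular, $K(x,y)$ has Pythagoras number $4$, and every function field of a curve over $K$ has Pythagoras number at most $3$. This answers a question of Becher, Daans, Grimm, Manzano-Flores and Zaninelli.

## 1. Introduction

The *Pythagoras number* $p(F)$ of a field $F$ is the least $m$ such that every sum of squares in $F$ is a sum of $m$ squares. If $F$ is nonreal, its *level* $s(F)$ is the least $m$ such that $-1$ is a sum of $m$ squares. A real field is *hereditarily pythagorean* if all its real algebraic extensions have Pythagoras number $1$. Becker [Be] proved that these are exactly the real fields $K$ with $p(K(x))=2$. Examples are $\mathbb R$ and $\mathbb R((t_1))\cdots((t_r))$.

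### Previous results

Pfister [Pf] proved that $p(K(x_1,\dots,x_n))\le 2^n$ when $K$ is real closed. For hereditarily pythagorean $K$, the best bounds I know of are the following.

* Becher, Daans, Grimm, Manzano-Flores and Zaninelli [BDGMZ] proved that $p(F)\le5$ for every function field in one variable $F/K$, and that $p(K(x,y))\le 8$. They ask whether the bounds $3$ and $4$ hold, and they expect that they do.
* The bounds $3$ and $4$ were known when $K$ has a henselian valuation with uniquely ordered residue field. See [BGV] for iterated Laurent series and [BDGMZ] for arbitrary value groups.
* For $n\ge3$, the Milnor conjecture gives $p(K(x_1,\dots,x_n))\le 2^{n+c}$ with $c=\operatorname{cd}_2K(\sqrt{-1})$; see [BDGMZ, §3]. Here $c$ can be arbitrarily large or infinite. Benoist [B1, Theorem 0.2] gains a factor of $2$ over fraction fields of excellent henselian local domains of positive dimension. For $\mathbb R((t_1))\cdots((t_r))$ with $r\geq1$, his bound is $2^{n+r-1}$.

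### New results

**Theorem A.** *Let $K$ be hereditarily pythagorean, and let $F/K$ have finite transcendence degree $d$.*

1. *If $F$ is nonreal, then $s(F)\le 2^d$ and $p(F)\le 2^d+1$.*
2. *If $F$ is real, then $p(F)\le 2^{d+1}-1$.*
3. *For every $n$, we have $p(K(x_1,\dots,x_n))\le 2^n$.*

**Corollary B.** *If $K$ is hereditarily pythagorean, then $p(K(x,y))=4$, and $p(F)\le3$ for every function field in one variable $F/K$.*

The bound $3$ is attained over $\mathbb R((t))$ [TVY]. We make no claim of optimality in Theorem A(3) for $n\ge3$. We also obtain a bound over other henselian fields that does not involve the value group.

**Theorem C.** *Let $K$ be a henselian valued field with arbitrary value group. Suppose that its residue field $k$ has characteristic $0$ and that $\operatorname{cd}_2k(\sqrt{-1})\le\delta$. Then $s(F)\le2^{d+\delta}$ for every nonreal extension $F/K$ of transcendence degree $d$. If $K$ is real, then $p(K(x_1,\dots,x_n))\le2^{n+\delta}$ for $n\geq1$.*

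### Method

Parts of our argument resemble the way Gupta and Mishra [GM, §§2, 4] handle valuations of arbitrary rank without regular models. They call a valuation *covert* if cancellation occurs in a given polynomial expression, and they detect this by the vanishing of a residue polynomial. They then lift the residual data along algebraic extensions that leave the residue field unchanged.

We work with a relation $1+f_1^2+\dots+f_m^2=0$, for which every valuation is covert. All extensions of the base valuation are then centred on one residual variety without real points (§4). Étale neighbourhoods play the role of the residue-preserving extensions (§6). We do not use the finiteness theorem of [GM].

Two further ingredients are needed. The first is a Wu formula over fields with pro-$2$ dihedral Galois group (§3). It is inspired by the use of Wu relations over $\mathbb R$ by Benoist and Wittenberg [BW], and by Feng's Wu formula over finite fields [Fe]. The second is a moving lemma (§5), suggested by a conjecture of Kerz, Esnault and Wittenberg [KEW, Conjecture 10.3]. The device of removing a hypersurface to make the special fibre affine comes from [SS] and [B1].

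## 2. Preliminaries

All fields have characteristic $0$. Put $\Lambda=\mathbb Z/2$. Unless stated otherwise, cohomology is étale with coefficients in $\Lambda$. Compactly supported cohomology of a $k$-variety is taken over $k$, not over $\bar k$. We write $\omega\in H^1$ for the Kummer class of $-1$.

We use the following known results.

**(F1)** A real field $K$ is hereditarily pythagorean if and only if $A=\operatorname{Gal}(\bar K/K(\sqrt{-1}))$ is abelian. In that case $G_K=A\rtimes\mathbb Z/2$, with action by inversion [Be, Chapter III].

**(F2)** A hereditarily pythagorean field has a henselian valuation, possibly trivial, whose residue field is hereditarily pythagorean with at most two orderings [Br]; see also [BDGMZ].

**(F3)** For a real field $E$ and $m\ge0$, the following are equivalent [BV, Theorem 3.5]:

* $s(L)\le2^m$ for all nonreal finite extensions $L/E$;
* $p(L)<2^{m+1}$ for all real finite extensions $L/E$;
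* $p(E(x))\le2^{m+1}$.

**(F4)** We have $s(F)\le2^m$ if and only if $\omega^{m+1}=0$ in $H^{m+1}(F)$ [EL, Vo].

For a scheme $X$ over $\mathbb Q$, put $X'=X\otimes_{\mathbb Q}\mathbb Q(\sqrt{-1})$. There is a long exact sequence

$$H^i(X)\xrightarrow{\rm res}H^i(X')\xrightarrow{\rm cor}H^i(X)\xrightarrow{\ \omega\ }H^{i+1}(X)\xrightarrow{\rm res}H^{i+1}(X'). \tag{1}$$

For varieties, the same sequence holds with compact supports.

For $N\ge2$, let $Q\subset\mathbb P^{N+1}_{\mathbb Q}$ be the quadric $y_0^2+\dots+y_{N+1}^2=0$, and let $T=Q\cap\{y_0\ne0\}$. Then

$$T(\mathbb C)=\{p+iq:\ p,q\in\mathbb R^{N+1},\ p\perp q,\ |q|^2=1+|p|^2\}$$

is the tangent bundle of $S^N$. Its quotient by complex conjugation is the total space of $\ell^\perp$, where $\ell$ is the tautological line bundle on $\mathbb{RP}^N$.

**Lemma 2.1.** *For every field $k$ there is a long exact sequence*

$$H^{i-N-1}(k)\xrightarrow{\omega^{N+1}}H^i(k)\to H^i(T_k)\to H^{i-N}(k)\xrightarrow{\omega^{N+1}}H^{i+1}(k).$$

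*The class $\omega$ is nilpotent on $Q$.*

*Proof.* The Hochschild–Serre spectral sequence of $T$ has two nonzero rows. This gives such a sequence, with multiplication by a class $e\in H^{N+1}(\mathbb Q)$. Since $H^*(T_{\mathbb R})=H^*(\mathbb{RP}^N)$, the image of $e$ in $H^{N+1}(\mathbb R)$ is $\omega^{N+1}$. By Tate's theorem, $H^i(\mathbb Q)\cong H^i(\mathbb R)$ for $i\ge3$. Hence $e=\omega^{N+1}$.

Finally, $Q$ is covered by $N+2$ open copies of $T$, and $\omega^{N+1}$ vanishes on each. So $\omega^{(N+1)(N+2)}=0$ on $Q$. ∎

**Lemma 2.2.** *Suppose that $\operatorname{cd}_2k(\sqrt{-1})\le\delta$. If $S$ is an affine $k$-scheme of finite type with a morphism to $Q$, then $H^i(S)=0$ for $i>\dim S+\delta$.*

*Proof.* In this range $H^i(S')=0$ by Artin vanishing. By (1), multiplication by $\omega$ is injective on $H^i(S)$ throughout this range. It is also nilpotent. ∎

## 3. Fields with dihedral Galois group

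In this section $G_k=\mathbb Z_2\rtimes\mathbb Z/2$, with action by inversion, and $L=k(\sqrt{-1})$ has Galois group $\mathbb Z_2$.

**Theorem 3.1.** *If $F/k$ is finitely generated and nonreal of transcendence degree $d$, then $\omega^{d+1}=0$ in $H^{d+1}(F)$.*

The group $G_k$ is the free pro-$2$ product of two subgroups of order $2$. Their fixed fields $R_1,R_2$ are real closed. Therefore

$$H^*(k)=\Lambda[a,b]/(ab),\qquad \omega=a+b,$$

where $a$ and $b$ restrict to $(\omega,0)$ and $(0,\omega)$ in $H^1(R_1)\times H^1(R_2)$.

### Duality

Call a $k$-scheme *admissible* if it is smooth, quasi-projective and equidimensional, and has a morphism to $Q$ for some $N$.

**Lemma 3.2.** *For admissible $X$ of dimension $e$, there is a trace $t_X:H_c^{2e+1}(X)\to\Lambda$ that induces isomorphisms*

$$H^i(X)\xrightarrow{\sim}H_c^{2e+1-i}(X)^\vee .$$

*The traces are compatible with proper pushforward and with extension by zero along open immersions.*

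*Proof.* Put $m=2e+1$. Over $L$, use the pushforward $t_{X_L}:H_c^m(X_L)\to H^1(L)=\Lambda$. The assertions for $X_L$ follow from geometric Poincaré duality and duality for the group $\mathbb Z_2$, as they do over a finite field. The groups $H^i(X_L)$ and $H^i_c(X_L)$ vanish for $i>m$. By (1) and the nilpotence of $\omega$, so do $H^i(X)$ and $H^i_c(X)$.

Thus $\operatorname{cor}:H_c^m(X_L)\to H_c^m(X)$ is onto. Its kernel is the image of $\operatorname{res}$, hence of $\operatorname{res}\circ\operatorname{cor}=1+\sigma$, where $\sigma$ generates $\operatorname{Gal}(L/k)$. Since $t_{X_L}$ is $\sigma$-invariant, there is a unique $t_X$ with $t_X\circ\operatorname{cor}=t_{X_L}$. The compatibilities follow from those over $L$.

By the projection formula, the pairings map (1) to the dual of its compactly supported version. We use descending induction on $i$; for $i>m$ both groups vanish. Suppose the duality map for $X$ is bijective in degree $i+1$. The last four terms of (1) and the four lemma give surjectivity in degree $i$. The first four terms then give injectivity. ∎

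### Wu classes

We use Steenrod squares on étale cohomology, defined through étale homotopy types [Fe, §3], [B2, §2.1]. Compactly supported cohomology is treated as the cohomology of a compactification relative to its boundary. Write $\operatorname{Sq}=\sum_i\operatorname{Sq}^i$, and extend $t_X$ by zero to the other degrees.

For admissible $X$ of dimension $e$, Lemma 3.2 defines a class $v(X)=\sum v_i(X)$ by

$$t_X(v(X)y)=t_X(\operatorname{Sq}y)\qquad\text{for all }y\in H_c^*(X).$$

Since $\operatorname{Sq}^{e+1}$ vanishes in degree $e$, we have

$$v_{e+1}(X)=0. \tag{2}$$

Put $W(X)=\operatorname{Sq}v(X)$. The map $\operatorname{Sq}$ is a ring automorphism of $H^*(X)$. By the Cartan formula, $W(X)$ is therefore the unique unit satisfying

$$t_X\big(W(X)^{-1}\operatorname{Sq}y\big)=t_X(y)\qquad\text{for all }y\in H_c^*(X). \tag{3}$$

Both $v$ and $W$ commute with restriction to open subschemes, because extension by zero commutes with $\operatorname{Sq}$ and with the traces.

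**Lemma 3.3.** *We have $W(T_k)=(1+\omega)^{N+1}$ in degrees at most $N$.*

*Proof.* The class $\omega$ is not a zero divisor in $H^*(k)$. Lemma 2.1 gives

$$\mathcal A:=H^*(T_k)=\Lambda[a,b]/(ab,\ a^{N+1}+b^{N+1}).$$

The top degree of $\mathcal A$ is $N+1$, and this component is spanned by $a^{N+1}=b^{N+1}$.

The lowest nonzero group $H_c^i(T_{\bar k})$ is $H_c^N(T_{\bar k})=\Lambda$. So $H_c^N(T_k)$ has a unique nonzero element $\tau$. Multiplication by $\tau$ is a map of Galois complexes $R\Gamma(T_{\bar k},\Lambda)[-N]\to R\Gamma_c(T_{\bar k},\Lambda)$. It is a quasi-isomorphism by the Thom isomorphism for $T(\mathbb C)$. Hence $H_c^*(T_k)$ is the free $\mathcal A$-module on $\tau$. By Lemma 3.2, $\varepsilon(x):=t_{T_k}(x\tau)$ is the coefficient of $a^{N+1}$ in $x$.

Write $\operatorname{Sq}\tau=\theta\tau$ with $\theta\in\mathcal A$. Over $\mathbb R$, the comparison with the cohomology of $T(\mathbb C)$ modulo conjugation respects Steenrod squares [B2, §2.1]. It sends $\tau$ to the Thom class of $\ell^\perp$, whose total Stiefel–Whitney class is $(1+\omega)^{-1}$. So $\operatorname{Sq}\tau=(1+\omega)^{-1}\tau$ over $\mathbb R$.

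Extensions of real closed fields do not change these cohomology groups. The same formula therefore holds over the real algebraic numbers, and then over $R_1$ and $R_2$. The map $\mathcal A\to H^*(T_{R_1})\times H^*(T_{R_2})$ is injective in degrees at most $N$. Thus $\theta=(1+\omega)^{-1}$ in those degrees.

Next we claim that

$$\varepsilon\big((1+\omega)^{-N-2}\operatorname{Sq}x\big)=\varepsilon(x)\qquad\text{for all }x\in\mathcal A .$$

For $x=1$, both sides vanish because $\omega^{N+1}=0$. For $x=a^j$ with $1\le j\le N+1$, put $r=N+1-j$. The left side is the coefficient of $a^r$ in $(1+a)^{-r-1}$, namely $\binom{2r}{r}$ modulo $2$. This is nonzero exactly when $r=0$, as required. The case $x=b^j$ is the same.

By (3), the claim shows that $W(T_k)=\theta(1+\omega)^{N+2}$. ∎

*Proof of Theorem 3.1.* Write $-1$ as a sum of $N+1$ squares in $F$, adding zeros so that $N\ge d+2$. This gives an $F$-point of $T$. By resolution of singularities, it extends to a morphism $f:X\to Q_k$, where $X$ is a smooth projective model of $F$.

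Benoist's relative Wu theorem [B2, §§2.4–2.5] states that

$$\operatorname{Sq}(f_*y)=f_*\big(w(N_f)\operatorname{Sq}y\big).$$

Here $N_f$ is the virtual normal bundle of $f$, of rank $N-d$. The class $w$ is multiplicative, and $w(E)=\prod_i(1+\omega+\lambda_i)$ for a bundle $E$ with Chern roots $\lambda_i$. It follows that

$$t_X\big(f^*W(Q_k)^{-1}w(N_f)\operatorname{Sq}y\big)=t_{Q_k}\big(W(Q_k)^{-1}\operatorname{Sq}f_*y\big)=t_X(y).$$

So $W(X)=f^*W(Q_k)\,w(N_f)^{-1}$, by (3).

Restrict to $\operatorname{Spec}F$, which maps into $T_k$ and on which all vector bundles are trivial. In degrees at most $N$, Lemma 3.3 gives

$$\operatorname{Sq}v(X)|_F=(1+\omega)^{N+1}(1+\omega)^{d-N}=(1+\omega)^{d+1}.$$

Let $P\in\Lambda[[u]]$ be the series with $P(z+z^2)=(1+z)^{d+1}$. Since $\operatorname{Sq}\omega=\omega+\omega^2$, we get $v(X)|_F=P(\omega)$ in degrees at most $N$. For $u=z+z^2$ we have $\mathrm du=\mathrm dz$ in characteristic $2$. So the coefficient of $u^{d+1}$ in $P$ is

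$$\operatorname{Res}_{u=0}\frac{P(u)\,\mathrm du}{u^{d+2}}=\operatorname{Res}_{z=0}\frac{\mathrm dz}{z^{d+2}(1+z)}=1 .$$

Thus $\omega^{d+1}=v_{d+1}(X)|_F$, which vanishes by (2). ∎

## 4. The residual variety, and the proof of Theorem C

Let $V$ be a henselian valuation ring with fraction field $K$ and residue field $k$ of characteristic $0$. Let $F/K$ be nonreal, and choose a relation

$$1+f_1^2+\dots+f_{N+1}^2=0,\qquad f_i\in F,\quad N\ge2 .$$

To bound $s(F)$, we may replace $F$ by $K(f_1,\dots,f_{N+1})$. This does not increase the transcendence degree, which we call $d$.

Let $\mathcal X\subset Q_V$ be the reduced closure of the point $(1:f_1:\dots:f_{N+1})$. It is integral, projective and dominant over $V$, with function field $F$. Its reduced special fibre $X\subset Q_k$ is nonempty of pure dimension $d$ [EGA IV, 14.3.10]. Concretely, given any extension of the valuation to $F$, divide the coordinates by one of least value. Their residues satisfy the equation of $Q$ and define a point of $X$. Both $\mathcal X$ and $X$ may be singular, and $\mathcal X$ need not be noetherian.

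By proper base change [SGA 4, XII 5.5], every bounded complex $\mathcal F$ of $\Lambda$-sheaves on $\mathcal X$ satisfies

$$H^q(\mathcal X,\mathcal F)\xrightarrow{\sim}H^q(X,\mathcal F|_X). \tag{4}$$

Since $V$ is henselian of residue characteristic $0$, we can fix a coefficient field $k\subset V$. Put $\mathbb P=\mathbb P_k^{N+1}$. We obtain a morphism $\mathcal X\to\mathbb P$ that extends the inclusion of $X$.

For a hypersurface $D\subset\mathbb P$ with complement $j:\mathbb P\setminus D\to\mathbb P$, put $\mathcal H=Rj_*\Lambda$. We use the same letter for its pullbacks. Suppose that $D$ does not contain $X$. Then the generic point of $\mathcal X$ maps outside $D$, so $\Lambda\to\mathcal H$ is an isomorphism at that point. Hence restriction to $F$ factors as

$$H^q(\mathcal X)\to H^q(\mathcal X,\mathcal H)\to H^q(F). \tag{5}$$

**Lemma 4.1.** *Let $S\subset\mathbb P$ be closed and let $e\ge1$. For a general hypersurface $D$ of degree $e$ over $k$, we have $H^*(S,\mathcal H)\cong H^*(S\setminus D)$.*

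*Proof.* Let $\Pi$ be the projective space of hypersurfaces of degree $e$. Let $J$ be the inclusion of the complement of the universal hypersurface into $\mathbb P\times\Pi$, and let $J_S$ be its base change to $S\times\Pi$.

The universal hypersurface is a smooth relative divisor over $\mathbb P$. Relative purity [SGA 4, XVI §3] gives $(RJ_*\Lambda)|_{S\times\Pi}\cong RJ_{S*}\Lambda$. By generic base change [SGA 4½, Th. finitude, 1.9], both direct images commute with restriction to the fibres over a dense open subset of $\Pi$. This subset has $k$-points because $k$ is infinite. ∎

*Proof of Theorem C.* Put $q=d+\delta+1$ and take $D$ general. By (4), Lemma 4.1 and Lemma 2.2,

$$H^q(\mathcal X,\mathcal H)\cong H^q(X\setminus D)=0 .$$

By (5), $\omega^q=0$ in $H^q(F)$. So $s(F)\le2^{d+\delta}$ by (F4). For the last assertion, apply (F3) to $E=K(x_1,\dots,x_{n-1})$. ∎

When the residue field is dihedral, Theorem C loses a factor of $2$ against Theorem A. The next two sections remove this loss.

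## 5. A moving lemma

Let $k$ be any field of characteristic $0$. Let $Y$ be a smooth projective $k$-scheme of pure dimension $d\ge1$. Let $B+D$ be a strict normal crossings divisor on $Y$, with $D$ smooth. Put $X^\circ=Y\setminus B$ and $D^\circ=D\cap X^\circ$, and let $u:X^\circ\to Y$ be the inclusion.

For a nowhere dense closed subset $Z\subset X^\circ$, let $j_Z:X^\circ\setminus Z\to X^\circ$ be the inclusion, and put

$$E(Z)=H_c^{d+1}(X^\circ,Rj_{Z*}\Lambda)=H^{d+1}(Y,u_!Rj_{Z*}\Lambda).$$

These groups form a direct system as $Z$ grows.

**Proposition 5.1.** *If $\beta\in E(D^\circ)$ vanishes at the generic points of $X^\circ$, then $\beta$ maps to zero in $E(Z)$ for some nowhere dense closed $Z\supset D^\circ$.*

*Proof.* We use the categories $\mathrm{DM}(-)=\mathrm{DM}_{\rm cdh}(-,\Lambda)$, and write $H_M^q(S)=\operatorname{Hom}_{\mathrm{DM}(S)}(\mathbf 1,\mathbf 1(d)[q])$. We need three standard facts.

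**(M1)** These categories have the six operations, localization triangles, and purity for smooth morphisms and smooth pairs. There is an étale realization to complexes of $\Lambda$-sheaves, which commutes with pullback and extension by zero [CD1], [CD2, §5.5].

**(M2)** For $p:S\to\operatorname{Spec}k$ separated of finite type, $p_!p^!\mathbf 1$ is naturally Voevodsky's motive $M(S)$ [CD1, §8]. Moreover $\operatorname{Hom}(\mathbf 1[n],M(S))$ is the Suslin homology $h_n(S)$ with coefficients in $\Lambda$ [MVW, Lecture 14]. This is the homology of the complex whose term $C_n(S)$ is the free $\Lambda$-module on the integral closed subschemes of $\Delta^n\times S$ that are finite and surjective over $\Delta^n\cong\mathbb A^n$.

**(M3)** For smooth $S$, the map $H_M^q(S)\to H^q(S)$ is bijective for $q\le d$ and injective for $q=d+1$. In degree $d+1$, its image consists of the classes that vanish at the generic points. This follows from the Beilinson–Lichtenbaum isomorphism $\Lambda(d)\simeq\tau_{\le d}R\epsilon_*\Lambda$, for $\epsilon:S_{\text{ét}}\to S_{\rm Zar}$ [Vo], and the injectivity theorem of Bloch and Ogus [BO].

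Put

$$E_M(Z)=\operatorname{Hom}_{\mathrm{DM}(Y)}\big(\mathbf 1,\ u_!j_{Z*}\mathbf 1(d)[d+1]\big).$$

Realization and adjunction give maps $E_M(Z)\to E(Z)$, compatible with enlarging $Z$. It suffices to prove the following two assertions.

*Step 1: $\beta$ comes from $E_M(D^\circ)$.* Put $U=Y\setminus D$ and $B_U=B\cap U$, with inclusions $j:U\to Y$ and $j_B:B_U\to B$.

The base change map $(j_*\mathbf 1)|_B\to j_{B*}\mathbf 1$ is an isomorphism. Indeed, on any intersection of components of $B$, the analogous assertion follows from purity, since $D$ is transverse to that intersection. The assertion for $B$ follows by Mayer–Vietoris for closed covers. The localization triangle of $j_*\mathbf 1$ along $B$ therefore gives an exact sequence

$$H_M^d(B_U)\to E_M(D^\circ)\to H_M^{d+1}(U)\to H_M^{d+1}(B_U).$$

It maps to the corresponding exact sequence

$$H^d(B_U)\to E(D^\circ)\to H^{d+1}(U)\to H^{d+1}(B_U).$$

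The first sentence of (M3) also holds for $B_U$, by Mayer–Vietoris and induction on the number of components.

By (M3), the image of $\beta$ in $H^{d+1}(U)$ lifts to some $m\in H_M^{d+1}(U)$. Since $H_M^{d+1}(B_U)\to H^{d+1}(B_U)$ is injective, $m$ vanishes on $B_U$. So $m$ lifts to $E_M(D^\circ)$. The realization of this lift differs from $\beta$ by a class from $H^d(B_U)\cong H_M^d(B_U)$. Correcting the lift by this class proves Step 1.

*Step 2: $\varinjlim_ZE_M(Z)=0$.* Let $p:X^\circ\to\operatorname{Spec}k$ be the structure map, so that $p^!\mathbf 1=\mathbf 1(d)[2d]$. Localization gives a triangle

$$M(Z)\to M(X^\circ)\to p_!j_{Z*}\mathbf 1(d)[2d].$$

Since $Y$ is proper, we obtain an exact sequence

$$h_{d-1}(Z)\to h_{d-1}(X^\circ)\to E_M(Z)\to h_{d-2}(Z)\to h_{d-2}(X^\circ).$$

The image in $X^\circ$ of an $n$-chain has dimension at most $n$. Hence $\varinjlim_ZC_n(Z)=C_n(X^\circ)$ for $n\le d-1$. In the direct limit, the first arrow is therefore surjective and the last is bijective. This proves Step 2. ∎

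## 6. Lifting from the special fibre

**Theorem 6.1.** *Let $V$ be a henselian valuation ring whose residue field $k$ has characteristic $0$ and satisfies $\operatorname{cd}_2k(\sqrt{-1})\le1$. Let $\mathcal X$, $X$, $F$ and $d$ be as in §4. If $\alpha\in H^{d+1}(\mathcal X)$ vanishes at the generic points of $X$, then it vanishes in $H^{d+1}(F)$.*

*Proof.* If $d=0$, then $X$ consists of its generic points, and $\alpha=0$ by (4). Assume $d\ge1$.

*Step 1: moving the class away from the singularities.* Choose a form $\varphi$ over $k$, of positive degree, that vanishes on the singular locus of $X$ and on no component of $X$. Put

$$S=X\cap\{\varphi=0\},\qquad X^\circ=X\setminus S .$$

Then $\dim S\le d-1$, and $X^\circ$ is smooth and affine. Let $\iota:X^\circ\to X$ be the inclusion. Choose a projective resolution $Y\to X$ that is an isomorphism over $X^\circ$ and such that $B=Y\setminus X^\circ$ is a strict normal crossings divisor.

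Let $h$ be a general form of the same degree as $\varphi$, and put $D=\{h=0\}$. By Bertini's theorem, $D$ is smooth, and its pullback to $Y$ is smooth and transverse to all strata of $B$. In particular $\mathcal H|_{X^\circ}=Rj_{D^\circ*}\Lambda$. By Lemmas 4.1 and 2.2,

$$H^{d+1}(S,\mathcal H)\cong H^{d+1}(S\setminus D)=0 .$$

So the image of $\alpha$ in $H^{d+1}(X,\mathcal H)$ comes from a class

$$\beta\in H^{d+1}(X,\iota_!\iota^*\mathcal H)=E(D^\circ).$$

This class vanishes at the generic points, because $\alpha$ does. By Proposition 5.1, it maps to zero in $E(Z)$ for some nowhere dense closed $Z\subset X^\circ$ containing $D^\circ$. Define $\mathcal G$ by the triangle

$$\mathcal G\to\mathcal H|_{X^\circ}\to Rj_{Z*}\Lambda .$$

Then $\mathcal G$ is a bounded complex on $X^\circ$ supported on $Z$, and

$$\text{the image of $\alpha$ in $H^{d+1}(X,\mathcal H)$ comes from $H^{d+1}(X,\iota_!\mathcal G)$.} \tag{6}$$

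We will extend $\iota_!\mathcal G\to\mathcal H$ to a map of complexes on $\mathcal X$ whose source vanishes at the generic point.

*Step 2: a residue-preserving extension.* Put $\mathcal X^\circ=\mathcal X\cap\{\varphi\ne0\}$. This is an affine scheme containing $X^\circ$ as a closed subscheme. Let $g=h/\varphi$ on $\mathcal X^\circ$, and let $g_0=g|_{X^\circ}$. The morphism

$$\mu:X^\circ\times_k\mathbb G_m\to\mathbb A^1_k,\qquad(x,\lambda)\mapsto\lambda g_0(x),$$

is smooth, because $g_0$ and its differential have no common zero. Pull $\mu$ back along $g:\mathcal X^\circ\to\mathbb A_k^1$. The result is a smooth affine $\mathcal X^\circ$-scheme, which has the section $x\mapsto(x,1)$ over $X^\circ$.

Over an affine base, a section of a smooth affine scheme along a closed subscheme extends to an étale neighbourhood of that subscheme [St, Tag 07M7]. We obtain an étale morphism $\pi:\mathcal U\to\mathcal X^\circ\subset\mathcal X$ with $\mathcal U\times_{\mathcal X}X=X^\circ$, together with morphisms $\rho:\mathcal U\to X^\circ$ and $\lambda:\mathcal U\to\mathbb G_m$, such that

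$$\rho|_{X^\circ}=\mathrm{id},\qquad\lambda|_{X^\circ}=1,\qquad\pi^*g=\lambda\cdot\rho^*g_0 . \tag{7}$$

The special fibre of $\rho^{-1}(Z)\to\operatorname{Spec}V$ has underlying space $Z$, so it has dimension less than $d$. By Chevalley's theorem [EGA IV, 13.1.3], the points at which this morphism has fibre dimension at least $d$ form a closed set. Remove this set from $\mathcal U$; this removes no point of $X^\circ$.

Now the generic fibre of $\rho^{-1}(Z)$ has dimension less than $d$. Since $F/K$ has transcendence degree $d$, no point of $\rho^{-1}(Z)$ lies over the generic point of $\mathcal X$. Therefore the complex

$$\widetilde{\mathcal G}=\pi_!\rho^*\mathcal G$$

restricts to zero on $\operatorname{Spec}F$. Its restriction to $X$ is $\iota_!\mathcal G$.

*Step 3: extending the map.* Let $\mathcal K$ be the derived direct image of $\Lambda$ under $\mathbb G_m\to\mathbb A^1_k$. The function $h/\varphi$ on $\mathbb P\cap\{\varphi\ne0\}$ is smooth along its zero set. Smooth base change therefore gives $\mathcal H|_{\mathcal X^\circ}\cong g^*\mathcal K$.

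Let $m,\mathrm{pr}:\mathbb G_m\times\mathbb A^1\to\mathbb A^1$ be multiplication and projection. By smooth base change again, both $m^*\mathcal K$ and $\mathrm{pr}^*\mathcal K$ are the derived direct image of $\Lambda$ from $\mathbb G_m\times\mathbb G_m$. The resulting isomorphism between them is the identity over $1\in\mathbb G_m$. Pull it back along $(\lambda,\rho^*g_0)$ and use (7). This gives an isomorphism

$$\rho^*(\mathcal H|_{X^\circ})\cong\pi^*\mathcal H$$

that is the identity on $X^\circ$. Hence the composite

$$\widetilde{\mathcal G}=\pi_!\rho^*\mathcal G\to\pi_!\rho^*(\mathcal H|_{X^\circ})\cong\pi_!\pi^*\mathcal H\to\mathcal H$$

restricts on $X$ to the map $\iota_!\mathcal G\to\mathcal H$ of Step 1.

Apply (4) to $\widetilde{\mathcal G}$ and to $\mathcal H$. By (6), the image of $\alpha$ in $H^{d+1}(\mathcal X,\mathcal H)$ comes from $H^{d+1}(\mathcal X,\widetilde{\mathcal G})$. Since $\widetilde{\mathcal G}$ vanishes on $\operatorname{Spec}F$, the factorization (5) shows that $\alpha$ vanishes in $H^{d+1}(F)$. ∎

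## 7. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* For (1), we may assume that $F/K$ is finitely generated. By (F4), we must show that $\omega^{d+1}=0$ in $H^{d+1}(F)$.

Let $K_2$ be the fixed field of a Sylow $2$-subgroup of $G_K$. It is a union of extensions of odd degree, so it is real. By (F1) it is hereditarily pythagorean. The algebra $F\otimes_KK_2$ is a finite product of nonreal fields of transcendence degree $d$ over $K_2$. By transfer, $H^*(F)\to H^*(F\otimes_KK_2)$ is injective. We may therefore assume that $G_K$ is a pro-$2$ group.

Let $V$ be the valuation ring given by (F2), and let $k$ be its residue field. Then $G_k$ is a quotient of $G_K$. By (F1), $G_k=A\rtimes\mathbb Z/2$ with $A$ an abelian pro-$2$ group. The group $A$ is torsion-free because $k(\sqrt{-1})$ is nonreal.

Since $k$ is pythagorean with at most two orderings, it has at most four square classes. The maximal elementary abelian quotient of $G_k$ is $A/2A\times\mathbb Z/2$, so $|A/2A|\le2$. Thus $A=0$ or $A=\mathbb Z_2$. In both cases $\operatorname{cd}_2k(\sqrt{-1})\le1$.

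Replace $F$ by a subfield and construct $\mathcal X$ and $X$ as in §4. The residue fields of the generic points of $X$ have transcendence degree $d$ over $k$. They are nonreal because $X\subset Q_k$. The class $\omega^{d+1}$ vanishes in each of them, by Lemma 2.2 if $A=0$ and by Theorem 3.1 if $A=\mathbb Z_2$. Theorem 6.1, applied to $\alpha=\omega^{d+1}$, gives $\omega^{d+1}=0$ in $H^{d+1}(F)$. So $s(F)\le2^d$.

The identity $4x=(x+1)^2-(x-1)^2$ gives $p(F)\le s(F)+1$. This proves (1).

Now apply (F3) with $E=K(x_1,\dots,x_d)$ and $m=d$. Its first condition holds by (1). The third condition gives (3) for $n=d+1$; the case $n=0$ holds by hypothesis. The second condition gives (2) for finitely generated $F$. The general case follows because every sum of squares lies, as a sum of squares, in a finitely generated subextension. ∎

*Proof of Corollary B.* The upper bounds are the cases $d=1$ and $n=2$ of Theorem A. The Motzkin polynomial $1+x^4y^2+x^2y^4-3x^2y^2$ is a sum of squares in $\mathbb Q(x,y)$, but not a sum of three squares in $\mathbb R(x,y)$ [CEP]. By Tarski's principle, it is not a sum of three squares in $R(x,y)$ for any real closed field $R$. Taking for $R$ a real closure of $K$ gives $p(K(x,y))\ge4$. ∎

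## References

[BDGMZ] K. J. Becher, N. Daans, D. Grimm, G. Manzano-Flores, M. Zaninelli, *Sums of squares in function fields over a henselian valued field*, arXiv:2302.11425, version of September 2026.

[BGV] K. J. Becher, D. Grimm, J. Van Geel, *Sums of squares in algebraic function fields over a complete discretely valued field*, Pacific J. Math. 267 (2014).

[BV] K. J. Becher, J. Van Geel, *Sums of squares in function fields of hyperelliptic curves*, Math. Z. 261 (2009).

[Be] E. Becker, *Hereditarily-Pythagorean fields and orderings of higher level*, IMPA, 1978.

[B1] O. Benoist, *Sums of squares in function fields over Henselian local fields*, Math. Ann. 376 (2020).

[B2] O. Benoist, *Steenrod operations and algebraic classes*, arXiv:2209.03685.

[BW] O. Benoist, O. Wittenberg, *The Wu relations in real algebraic geometry*, arXiv:2405.11603.

[BO] S. Bloch, A. Ogus, *Gersten's conjecture and the homology of schemes*, Ann. Sci. École Norm. Sup. 7 (1974).

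[Br] L. Bröcker, *Characterization of fans and hereditarily pythagorean fields*, Math. Z. 151 (1976).

[CEP] J. W. S. Cassels, W. J. Ellison, A. Pfister, *On sums of squares and on elliptic curves over function fields*, J. Number Theory 3 (1971).

[CD1] D.-C. Cisinski, F. Déglise, *Integral mixed motives in equal characteristic*, Doc. Math., Extra Vol. Merkurjev (2015).

[CD2] D.-C. Cisinski, F. Déglise, *Étale motives*, Compos. Math. 152 (2016).

[EL] R. Elman, T. Y. Lam, *Pfister forms and K-theory of fields*, J. Algebra 23 (1972).

[Fe] T. Feng, *Étale Steenrod operations and the Artin–Tate pairing*, Compos. Math. 156 (2020).

[GM] P. Gupta, S. C. Mishra, *A ruled residue theorem for function fields of hyperelliptic curves*, arXiv preprint, July 2025.

[KEW] M. Kerz, H. Esnault, O. Wittenberg, *A restriction isomorphism for cycles of relative dimension zero*, Camb. J. Math. 4 (2016).

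[MVW] C. Mazza, V. Voevodsky, C. Weibel, *Lecture notes on motivic cohomology*, AMS, 2006.

[Pf] A. Pfister, *Zur Darstellung definiter Funktionen als Summe von Quadraten*, Invent. Math. 4 (1967).

[SS] S. Saito, K. Sato, *A finiteness theorem for zero-cycles over p-adic fields*, Ann. of Math. 172 (2010).

[St] *The Stacks Project*.

[TVY] S. V. Tikhonov, J. Van Geel, V. I. Yanchevskiĭ, *Pythagoras numbers of function fields of hyperelliptic curves with good reduction*, Manuscripta Math. 119 (2006).

[Vo] V. Voevodsky, *Motivic cohomology with $\mathbb Z/2$-coefficients*, Publ. Math. IHÉS 98 (2003).

EGA and SGA are cited with their standard numbering.
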